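\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GL}{\mathit{GL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
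\DeclareMathOperator{\Area}{Area}

\title{Rational polyhedra and dense orbits of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\GL^+(2,\bR)$-orbit closure of the unfolding of almost every convex polyhedron, and almost every polygon, with $n\geq 4$ vertices and prescribed rational angles, for all angles outside a finite list of hyperplanes. The orbit closure is as large as possible: it is a component of a stratum of abelian or quadratic differentials. There are no excluded angles when $n \geq 100$, and none for convex polyhedra whose cone angles exceed $4\pi/3$. For instance, an open dense set of polyhedra with the cone angles of the dodecahedron have an orbit closure of complex dimension $90$, whereas the orbit of the regular dodecahedron is closed. The proof rests on a rule for multiplying differentials on an orbit closure, and uses no computer calculation.
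\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the translation surfaces that arise by unfolding rational polyhedra. Athreya, Aulicino and Hooper \cite{AAH} used the fact that the Platonic solids unfold to lattice surfaces, whose orbits under $\GL^+(2,\bR)$ are closed, to classify the closed saddle connections on the dodecahedron. We show that, for nearly all rational angles, a typical polyhedron lies at the opposite extreme: the orbit of its unfolding is dense in a stratum component.

The unfolding was introduced by Fox and Kershner \cite{FK36} in 1936. In 1989, Veech \cite{Veech89} found that regular polygons unfold to lattice surfaces, and deduced asymptotics for their periodic billiard paths. Eskin, Mirzakhani and Mohammadi \cite{EMi,EMM} later proved that every orbit closure is linear in period coordinates, and that it determines the averaged growth rate of closed geodesics. To apply their theorem to a polyhedron or a billiard table, one has to know which orbit closure it generates. The ergodicity of the action on strata does not decide this, because unfoldings almost always lie in a locus of large codimension.

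The answer can be surprising. There are sporadic lattice triangles \cite{KS00}, and Eskin, McMullen, Mukamel and Wright \cite{EMMW} found six choices of angles for which all quadrilaterals unfold into an exceptional orbit closure of dimension four. Mirzakhani and Wright \cite{MW} observed that almost all polygons with given rational angles have the same orbit closure. They proved that it is as large as possible for infinitely many choices of angles, including those of infinitely many triangles. Their criterion has since been used to rule out most lattice triangles \cite{LNZ,ACO}. Gong, Lin and Sanchez \cite{GLS} studied the unfoldings of right regular prisms. Recently, Apisa and Aygun \cite{AA} determined the generic orbit closure for rational cone surfaces of positive genus, and showed that exceptional behavior can occur only in genus zero. Genus zero is the case of polyhedra and polygons, and it is the case we treat.

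An \emph{angle vector} is a tuple $\mu=(\mu_1,\dots,\mu_n)$ of non-zero rational numbers in $(-1,1)$ with sum $2$. We write $k$ for their least common denominator and $\cP_\mu$ for the space of flat spheres with cone angles $2\pi(1-\mu_i)$. These spaces contain all rational convex polyhedra and the doubles of all simply connected rational polygons. If $k$ is even, every unfolding has an involution with derivative $-I$, and so does every surface in its orbit closure.

\begin{definition}
A sphere in $\cP_\mu$ has \emph{maximal orbit closure} if the orbit closure of its unfolding is a component of a stratum of abelian differentials ($k$ odd), or the locus of orientation double covers of a component of a stratum of quadratic differentials ($k$ even).
\end{definition}

\begin{theorem}\label{thm:main}
There are constants $C(n)$ with the following property. Let $\mu$ be an angle vector with $n\geq 4$ that satisfies one of these conditions:
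\begin{enumerate}
\item[(A)] every cone angle lies strictly between $4\pi/3$ and $2\pi$;
\item[(B)] $n\geq 100$;
\item[(C)] $\sum h_i\mu_i\notin\bZ$ whenever $h_1,\dots,h_n$ are integers, not all equal, with $|h_i|\leq C(n)$.
\end{enumerate}
Then almost every sphere in $\cP_\mu$ has maximal orbit closure. If $k\notin\{2,3,4,6\}$, the remaining spheres form a closed set which is locally a finite union of proper linear subspaces.
\end{theorem}

Thus the angle vectors with $n\geq4$ that are not covered lie on finitely many hyperplanes in total. In particular, the examples of \cite{EMMW} have no analogue with $100$ or more vertices. The same holds for billiard tables, convex or not.

\begin{corollary}\label{cor:polygons}
Let $\mu$ be as in Theorem \ref{thm:main}. Then the double of almost every polygon with angles $\pi(1-\mu_i)$ has maximal orbit closure. If $k\notin\{2,3,4,6\}$, this holds on an open dense set of such polygons.
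\end{corollary}

Let $N(X,R)$ be the number of maximal cylinders of circumference at most $R$ on a translation surface $X$. If $\cM$ is a stratum component, or the locus of double covers of one, there is a constant $c(\cM)$ such that $N(X,R)\sim c(\cM)R^2$ for almost every $X\in\cM$ of area one \cite{EMa}. Our theorem transfers this constant to polyhedra and polygons.

\begin{corollary}\label{cor:count}
Let $\mu$ be as in Theorem \ref{thm:main}. For almost every sphere in $\cP_\mu$, and almost every polygon with angles $\pi(1-\mu_i)$, the unfolding $X$ satisfies
$$\lim_{t\to\infty}\frac1t\int_0^t N(X,e^s)\,e^{-2s}\,ds=\frac{c(\cM)}{\Area(X)},$$
where $\cM$ is the ambient stratum component or locus of double covers.
\end{corollary}

Condition (A) holds for the angles of the cube, the icosahedron, the dodecahedron and all the Archimedean solids. Table \ref{table:platonic} lists the results for the Platonic angles. For the dodecahedron we obtain:

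\begin{corollary}\label{cor:dodec}
An open dense set of convex polyhedra with twenty cone angles $9\pi/5$ unfold to surfaces whose orbit closure is the $90$-dimensional locus of double covers of a component of $\cQ(7^{20})$.
\end{corollary}

\begin{remark}
One cannot replace ``almost every'' by ``every'' in (A) or (B), because of the regular dodecahedron and the doubles of regular polygons. By \cite{EMMW}, some hypothesis on the angles is also needed. We do not classify the exceptional shapes, and we do not settle the angle vectors that fail all three conditions. We have not computed $C(n)$.
\end{remark}

Our starting point is an idea of Mirzakhani and Wright \cite[\S7]{MW}, who built on work of McMullen \cite{McM03} and M\"oller \cite{Mol06}. By a theorem of Filip, the period matrix has a block form along an orbit closure, so its off-diagonal derivatives vanish. They differentiate along the orbit, and obtain an integral which must be shown to be non-zero. We differentiate in all tangent directions at once, and we allow differentials with simple poles. This has two advantages:
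\begin{itemize}
\item The vanishing of the derivatives now says that an explicit meromorphic differential is exact. This can be refuted by counting zeros and poles (\S\ref{sect:rules}).
\item The method sees relative periods, so it determines the whole tangent space of the orbit closure. No classification of orbit closures of large rank is needed.
\end{itemize}
The problem then becomes one about the fractional parts of multiples of $\mu$.

\subsubsection*{Organization}
In \S\ref{sect:prelim}, we describe unfoldings as cyclic covers and state the results on orbit closures that we use. In \S\ref{sect:products}, we prove the multiplication rule, and in \S\ref{sect:rules}, we specialize it to unfoldings. Case (A) follows quickly, in \S\ref{sect:convex}. In \S\ref{sect:sieve}, we prove the estimates on fractional parts needed for cases (B) and (C), which are completed in \S\ref{sect:field}. The exceptional set and the corollaries are treated in \S\ref{sect:conseq}.

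\section{Unfoldings and orbit closures}\label{sect:prelim}

We recall the algebraic description of the unfolding (\S\ref{sect:cyclic}) and of its differentials (\S\ref{sect:eigen}), and then the structure theory of orbit closures (\S\ref{sect:closures}). All cohomology has complex coefficients.

\subsection{Cyclic covers}\label{sect:cyclic}

We identify $\cP_\mu$ with the space of $k$-differentials
$$\lambda\prod_{i=1}^n (z-z_i)^{-k\mu_i}\,(dz)^k,\qquad \lambda\in\bC^*,\quad z_1,\dots,z_n\in\bC\text{ distinct},$$
up to isomorphisms preserving the labels. It is a connected complex manifold of dimension $n-2$. The factor $\lambda$ does not affect orbit closures, and we take $\lambda=1$ in formulas. The \emph{unfolding} is the compact Riemann surface $X$ with the holomorphic $1$-form $\omega$ given by
$$y^k=\prod_i(z-z_i)^{k\mu_i},\qquad \omega=\frac{dz}{y}.$$
The covering $z:X\to\bC P^1$ is unramified over $\infty$. Let $\Sigma$ be the set of zeros of $\omega$. It lies over $\{z_1,\dots,z_n\}$, and it is non-empty in all the cases we consider.

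Let $\zeta=e^{2\pi i/k}$, and let $g$ be the deck transformation $y\mapsto\zeta^{-1}y$. A function, form or cohomology class has \emph{character} $a\in\bZ/k$ if $g^*$ multiplies it by $\zeta^a$. For a $g^*$-invariant space $E$, we write $E_a$ for the subspace of character $a$. The form $\omega$ has character $1$, and its class in $H^1(X,\Sigma)_1$ is a local coordinate on $\cP_\mu$ \cite{Veech93,Thurston,BCGGM}.

\subsection{Eigenforms}\label{sect:eigen}

Let $F\neq0$ be a meromorphic function of character $a$. Then $F^k$ is a rational function of $z$, and for $w\in\bC P^1$ we set $\ord_wF=\frac1k\ord_wF^k$. We abbreviate $\ord_{z_i}$ to $\ord_i$. Since $Fy^a$ is a rational function of $z$,
\begin{equation}\label{eq:orders}
\sum_{w\in\bC P^1}\ord_wF=0,\qquad \ord_iF\equiv-a\mu_i \pmod 1.
\end{equation}
If $\ord_iF$ is not an integer, then differentiating with respect to $z$ lowers it by exactly one. For a form $\psi=F\,dz$ we set $\ord_i\psi=\ord_iF$. The form is holomorphic over $z_i$ if $\ord_i\psi>-1$, and it has simple poles there if $\ord_i\psi=-1$.

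Let $\Omega$ be the space of holomorphic $1$-forms on $X$. Writing $\{x\}$ for the fractional part of $x$, define
$$S(a)=\sum_{i=1}^n\{a\mu_i\},\qquad \alpha_a=y^{-a}\prod_i(z-z_i)^{\lfloor a\mu_i\rfloor}\,dz.$$
The number $S(a)$ is an integer with $0\leq S(a)\leq n-1$, and it is positive when $a\neq0$ in $\bZ/k$. We have $\ord_i\alpha_a=-\{a\mu_i\}$, and examining the point $\infty$ gives
\begin{equation}\label{eq:basis}
\Omega_a=\{r(z)\,\alpha_a:\ r\text{ a polynomial of degree at most }S(a)-2\}.
\end{equation}
In particular, $\Omega_a\neq 0$ exactly when $S(a)\geq2$. If $u$ is a unit of $\bZ/k$, then no $u\mu_i$ is an integer, so $S(u)+S(-u)=n$ and $\dim H^1(X)_u=n-2$.

\subsection{Orbit closures}\label{sect:closures}

In this subsection and in \S\ref{sect:products}, $(X,\omega)$ may be any translation surface with non-empty zero set $\Sigma$.

\begin{theorem}[\cite{EMi,EMM}]\label{thm:EMM}
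Each $\GL^+(2,\bR)$-orbit closure is a properly immersed connected suborbifold of its stratum. In the period coordinates $H^1(X,\Sigma)$, it is locally a finite union of linear subspaces defined over $\bR$. There are only countably many orbit closures.
\end{theorem}

Let $\cM$ be the orbit closure of $(X,\omega)$. The points of $\cM$ lying on more than one of these subspaces form a closed, invariant, proper subset, which therefore does not contain $(X,\omega)$. So near $(X,\omega)$ the orbit closure is a single subspace
$$T\subset H^1(X,\Sigma),$$
and $T$ is preserved by the orientation preserving affine automorphisms of $(X,\omega)$. Let $V\subset H^1(X)$ be the image of $T$. The \emph{rank} of $\cM$ is $\frac12\dim V$. The group $\Aut(\bC)$ acts on cohomology through the coefficients.

\begin{theorem}[Wright, Filip]\label{thm:WF}
Let $\sigma\in\Aut(\bC)$.
\begin{enumerate}
\item Either $\sigma T=T$ or $\sigma V\cap V=0$.
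\item The space $\sigma V$ is invariant under complex conjugation. At each point of $\cM$ near $(X,\omega)$, it is spanned by the holomorphic forms it contains and their conjugates.
\item At each such point, if the absolute class of a holomorphic form lies in $V$, then its relative class lies in $T$.
\end{enumerate}
\end{theorem}

Part (1) holds because $T$ is defined over a number field, and the conjugates of $V$ under the different embeddings of the smallest such field are in direct sum \cite[Theorems 1.1 and 1.5]{Wright}. The degree of this field is called the \emph{degree} of $\cM$. Part (2) says that these conjugates are real variations of Hodge structure \cite{Filip1}. Part (3) is the theorem of \cite{Filip2} that $T$ is compatible with the mixed Hodge structure on $H^1(X,\Sigma)$.

\section{Products of differentials}\label{sect:products}

In this section we study the annihilator of $T$, and show how to produce elements of it by multiplying differentials.

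\subsection{The annihilator}

Each class in $H^1(X,\Sigma)$ is represented by a closed form $\eta$ vanishing near $\Sigma$. The formula $\langle\eta,\psi\rangle=\int_X\eta\wedge\psi$ gives a perfect pairing with $H^1(X\smallsetminus\Sigma)$. Let
$$N\subset H^1(X\smallsetminus\Sigma)$$
be the annihilator of $T$. We regard $H^1(X)$ as a subspace of $H^1(X\smallsetminus\Sigma)$, so that $N\cap H^1(X)$ is the symplectic complement $V^\perp$. By Theorem \ref{thm:WF}(2),
\begin{equation}\label{eq:Omega}
\Omega=(\Omega\cap V)\oplus(\Omega\cap V^\perp).
\end{equation}

Let $\cL$ be the space of meromorphic $1$-forms with at most simple poles, all lying in $\Sigma$. Then $H^1(X\smallsetminus\Sigma)=\cL\oplus\overline\Omega$. We set $N^1=N\cap\cL$.

Suppose $\xi$ is a smooth closed form which is holomorphic near $\Sigma$. Then its relative class satisfies
\begin{equation}\label{eq:pairing}
\langle[\xi],\beta\rangle=\int_X\xi\wedge\beta\qquad\text{for all }\beta\in\cL.
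\end{equation}
Indeed, the class is represented by $\xi-d(\rho F)$, where $F$ is the local primitive of $\xi$ vanishing on $\Sigma$, and $\rho$ is a cutoff function equal to $1$ near $\Sigma$. The integral of $d(\rho F)\wedge\beta$ vanishes by Stokes' theorem, since $F\beta$ has no poles.

\begin{lemma}\label{lem:split}
We have $N=N^1\oplus\overline{\Omega\cap V^\perp}$.
\end{lemma}

\begin{proof}
The right side is contained in $N$. Conversely, write an element of $N$ as $\beta+\bar\gamma$ with $\beta\in\cL$ and $\gamma\in\Omega$. If $\alpha\in\Omega\cap V$, then $[\alpha]\in T$ by Theorem \ref{thm:WF}(3), and $\langle[\alpha],\beta\rangle=0$ by \eqref{eq:pairing}. Hence $\int\alpha\wedge\bar\gamma=0$. Also $\int\bar\alpha\wedge\bar\gamma=0$, so $\bar\gamma\in V^\perp\subset N$. It follows that $\beta\in N$.
\end{proof}

\subsection{The multiplication rule}

The computation in the next proof is the Ahlfors--Rauch variational formula in period coordinates; compare \cite{Mol08,KK}.

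\begin{proposition}\label{prop:product}
Suppose that one of the following holds:
\begin{enumerate}
\item $\alpha\in\Omega\cap\sigma V$ and $\beta\in\Omega\cap(\sigma V)^\perp$ for some $\sigma\in\Aut(\bC)$;
\item $\alpha\in\Omega\cap V$ and $\beta\in N^1$.
\end{enumerate}
Then the class of the meromorphic $1$-form $\alpha\beta/\omega$ lies in $N$.
\end{proposition}

\begin{proof}
In case (2), let $\sigma$ be the identity. Let $\eta$ be a closed form vanishing near $\Sigma$ with $[\eta]\in T$. For small real $t$, the form $\omega_t=\omega+t\eta$ defines a translation surface $X_t\in\cM$ on the same smooth surface. Its complex structure agrees with that of $X$ near $\Sigma$.

By Theorem \ref{thm:WF}(2), the holomorphic forms on $X_t$ with class in $\sigma V$ form a space of constant dimension. So we can extend $\alpha$ to a smooth family $\alpha(t)=f_t\omega_t$ of such forms. Its derivative at $t=0$ is a closed form $\xi$, holomorphic near $\Sigma$, and on $X\smallsetminus\Sigma$ we have
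$$\xi=\dot f\,\omega+\frac{\alpha}{\omega}\,\eta.$$

We claim that $\int\xi\wedge\beta=0$. In case (1), this holds because the class of $\xi$ lies in $\sigma V$. In case (2), the relative classes of the forms $\alpha(t)$ lie in $T$ by Theorem \ref{thm:WF}(3). So does that of $\xi$, and the claim follows from \eqref{eq:pairing}. Since $\omega\wedge\beta=0$, we conclude that
$$0=\int_X\xi\wedge\beta=\int_X\eta\wedge\frac{\alpha\beta}{\omega}.$$
As $[\eta]\in T$ was arbitrary, this proves the proposition.
\end{proof}

\section{The orbit closure of a generic unfolding}\label{sect:rules}

We now return to unfoldings. We fix a generic one (\S\ref{sect:generic}), show that the forms $\alpha\beta/\omega$ are rarely exact (\S\ref{sect:exact}), and deduce three rules that restrict $N$ (\S\ref{sect:three}).

\subsection{Generic spheres}\label{sect:generic}

For an orbit closure $\cM'$, let $Z(\cM')\subset\cP_\mu$ be the set of spheres whose unfolding lies in $\cM'$. It is closed, and locally a finite union of complex linear subspaces. Since $\cP_\mu$ is connected, either $Z(\cM')=\cP_\mu$ or all these subspaces are proper.

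Call a sphere \emph{generic} if it lies in none of the proper sets $Z(\cM')$. By Theorem \ref{thm:EMM}, almost every sphere is generic. The orbit closure of a generic sphere contains the unfolding of every sphere in $\cP_\mu$. Therefore, as observed in \cite{MW}, all generic spheres have the same orbit closure $\cM_\mu$.

Until \S\ref{sect:conseq}, $(X,\omega)$ is the unfolding of a generic sphere. Then $T$ contains $H^1(X,\Sigma)_1$. Since $g$ is affine, the spaces $T$, $V$, $N$ and $N^1$ are sums of their eigenspaces. By Lemma \ref{lem:split} and \eqref{eq:Omega},
\begin{equation}\label{eq:conseq}
N^1_c=0\ \Longrightarrow\ \Omega_c\subset V,\qquad\qquad N^1_c=N^1_{-c}=0\ \Longrightarrow\ N_c=N_{-c}=0.
\end{equation}

Call $c\in\bZ/k$ \emph{odd} if it is the class of an odd integer. When $k$ is odd, every class is odd.

\begin{lemma}\label{lem:goal}
If $N^1_c=0$ for every odd $c$, then generic spheres have maximal orbit closure.
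\end{lemma}

\begin{proof}
By \eqref{eq:conseq}, $N_c=0$ for all odd $c$. Since $H^1(X,\Sigma)_{-c}$ is dual to $H^1(X\smallsetminus\Sigma)_c$, the space $T$ contains all the odd eigenspaces. If $k$ is odd, $T$ is the tangent space of the stratum. If $k$ is even, the odd eigenspaces span the $(-1)$-eigenspace of the involution $g^{k/2}$. This is the tangent space of the locus of double covers, which is closed and invariant and so contains $\cM_\mu$. In either case $\cM_\mu$ has full dimension in the ambient component, and is therefore equal to it.
\end{proof}

We say that $\sigma\in\Aut(\bC)$ \emph{lies over} the unit $u\in(\bZ/k)^\times$ if $\sigma(\zeta)=\zeta^u$. Such a $\sigma$ sends classes of character $a$ to classes of character $ua$. Define
$$\Gamma=\{u\in(\bZ/k)^\times:\ V_u\neq0\}.$$

\begin{lemma}\label{lem:Gamma}
If $\sigma$ lies over $u$, then $H^1(X)_u\subset\sigma V$, and
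$$u\in\Gamma\iff\sigma V\cap V\neq0\iff\sigma T=T.$$
The set $\Gamma$ is a subgroup containing $-1$. For $u\in\Gamma$ we have $\Omega_u\subset V$ and $N_u=0$.
\end{lemma}

\begin{proof}
Since $T\supset H^1(X,\Sigma)_1$, we have $\sigma T\supset H^1(X,\Sigma)_u$ and $\sigma V\supset H^1(X)_u\neq0$. If $u\in\Gamma$, then $\sigma V\cap V$ contains $V_u\neq0$. A non-zero intersection forces $\sigma T=T$ by Theorem \ref{thm:WF}(1). Finally, $\sigma T=T$ gives $H^1(X,\Sigma)_u\subset T$ and $H^1(X)_u\subset V$, so $u\in\Gamma$. Thus $\Gamma$ is the image of the stabilizer of $T$ in $\Aut(\bC)$, which contains complex conjugation. For $u\in\Gamma$ we have $H^1(X,\Sigma)_{-u}\subset T$, and hence $N_u=0$.
\end{proof}

\subsection{Products that are not exact}\label{sect:exact}

If $\alpha$ and $\beta$ have characters $a$ and $c$, then $\alpha\beta/\omega$ has character $a+c-1$.

\begin{lemma}\label{lem:exact}
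Let $a,c\in\bZ/k$, let $b=a+c-1$, and let $\beta\in\cL_c$ be non-zero. Suppose that one of the following holds:
\begin{enumerate}
\item $b$ is a unit, $S(a)=2$ and $c\neq0$;
\item $b$ is a unit and $S(a)\geq3$;
\item every $\mu_i$ is positive and $S(a)\geq4$.
\end{enumerate}
Then there is an $\alpha\in\Omega_a$ such that $\alpha\beta/\omega$ is not exact on $X\smallsetminus\Sigma$.
\end{lemma}

\begin{proof}
Suppose not, and let $\psi=\alpha_a\beta/\omega$. By \eqref{eq:basis}, there are meromorphic functions $F_j$, with poles only in $\Sigma$, such that
$$z^j\psi=dF_j\qquad\text{for }0\leq j\leq S(a)-2.$$
By averaging over the deck group, we may assume that each $F_j$ has character $b$. Put
$$o_i=\ord_i\psi=\mu_i-\{a\mu_i\}+\ord_i\beta.$$
We have $\ord_i\beta\geq-1$, with equality possible only if $c\mu_i\in\bZ$. Hence
\begin{equation}\label{eq:sum}
\sum_io_i\geq 2-S(a)-n,\qquad\text{with strict inequality if }c\neq0.
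\end{equation}
By \eqref{eq:orders}, the order at $z_i$ of a function of character $b$ is an integer exactly when $b\mu_i$ is. This never happens if $b$ is a unit.

In case (1), we have $\ord_iF_0=o_i+1$ for all $i$, and $F_0$ has no other poles. So $\sum(o_i+1)\leq0$ by \eqref{eq:orders}, which contradicts \eqref{eq:sum}.

In case (2), let $H=zF_0-F_1$, so that $d^2H/dz^2=\psi/dz$. Then $\ord_iH=o_i+2$ for all $i$, and the only other possible pole of $H$ is a simple pole at $\infty$. Therefore
$$1\geq\sum_i(o_i+2)\geq n+2-S(a)\geq3,$$
a contradiction.

In case (3), we have $o_i>-2$ for all $i$, since $\mu_i>0$. If $b\mu_i\in\bZ$, then $o_i$ is an integer, and it is not $-1$ because an exact form has no simple poles. So $\psi$ and the functions $F_j$ are regular over such a point $z_i$. If $b=0$, this makes $\psi$ a non-zero holomorphic form on the sphere, which is impossible. If $b\neq0$, then at least two of the numbers $b\mu_i$ are not integers, since their sum is an integer. Let $H=z^2F_0-2zF_1+F_2$, so that $d^3H/dz^3=2\psi/dz$. Whenever $b\mu_i\notin\bZ$ we have $\ord_iH=o_i+3>1$. The only possible pole of $H$ is at $\infty$, and it has order at most two. This contradicts \eqref{eq:orders}.
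\end{proof}

\subsection{Three rules}\label{sect:three}

\begin{proposition}\label{prop:rules}
The following statements hold.
\begin{enumerate}
\item[(R1)] If $u$ and $2-u$ are units with $S(u)\geq2$ and $S(2-u)\geq2$, then $(2-u)/u\in\Gamma$.
\item[(R2)] Suppose that $\Omega_a\subset V$ and $a+c-1\in\Gamma$. If $S(a)\geq3$, or if $S(a)=2$ and $c\neq0$, then $N^1_c=0$.
\item[(R3)] Suppose that every $\mu_i$ is positive, $\Omega_a\subset V$ and $N_{a+c-1}=0$. If $S(a)\geq4$, then $N^1_c=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (R1), let $\sigma$ lie over $u$ and put $c=2-u$. Then $\Omega_u\subset\sigma V$. If $c/u\notin\Gamma$, then $(\sigma V)_{-c}=\sigma(V_{-c/u})=0$, so the holomorphic form $\alpha_c$ lies in $(\sigma V)^\perp$. By Proposition \ref{prop:product}(1), the class of $\alpha\alpha_c/\omega$ lies in $N_1=0$ for every $\alpha\in\Omega_u$. This contradicts Lemma \ref{lem:exact}.

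In (R2) and (R3) we have $N_{a+c-1}=0$. If $\beta\in N^1_c$, then Proposition \ref{prop:product}(2) shows that $\alpha\beta/\omega$ is exact for every $\alpha\in\Omega_a$. So $\beta=0$ by Lemma \ref{lem:exact}.
\end{proof}

\section{Convex polyhedra without sharp vertices}\label{sect:convex}

In case (A), the rule (R3) suffices.

\begin{proposition}\label{prop:A}
If (A) holds, then generic spheres have maximal orbit closure.
\end{proposition}

\begin{proof}
Condition (A) says that $0<\mu_i<1/3$ for all $i$. Hence $n\geq7$, and
$$S(-1)=n-2\geq5,\qquad S(3)=6.$$
By Lemma \ref{lem:Gamma}, we have $N_{\pm1}=0$ and $\Omega_{-1}\subset V$. Rule (R3) with $(a,c)=(-1,3)$ gives $N^1_3=0$, so $\Omega_3\subset V$ by \eqref{eq:conseq}.

Now suppose that $N_m=N_{-m}=0$ for an odd integer $m$. Rule (R3) with $(a,c)=(-1,m+2)$ gives $N^1_{m+2}=0$, and with $(a,c)=(3,-m-2)$ it gives $N^1_{-m-2}=0$. By \eqref{eq:conseq}, $N_{m+2}=N_{-m-2}=0$. By induction $N_c=0$ for every odd $c$, and Lemma \ref{lem:goal} applies.
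\end{proof}

\begin{example}[The Platonic angles]\label{ex:platonic}
Proposition \ref{prop:A} applies to the angles of the cube, icosahedron and dodecahedron. Here $n=2k$ and $\mu_i=1/k$, with $k=4,6,10$. The unfolding has $2k$ zeros of order $k-2$. Each is fixed by $g^{k/2}$, and gives a zero of order $k-3$ of the quotient quadratic differential. For the octahedron, $k=3$ and $S(-1)=4$, so (R2) with $(a,c)=(-1,0)$ gives $N^1_0=0$. Since $N_{\pm1}=0$, Lemma \ref{lem:goal} applies here as well.
\end{example}

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c}
Cone angles of the & $k$ & Stratum of unfolding & Generic orbit closure & Dimension\\
\hline
Octahedron & $3$ & $\cH(1^6)$ & $\cH(1^6)$ & $13$\\
Cube & $4$ & $\cH(2^8)$ & $\cQ(1^8)$ & $12$\\
Icosahedron & $6$ & $\cH(4^{12})$ & $\cQ(3^{12})$ & $30$\\
Dodecahedron & $10$ & $\cH(8^{20})$ & $\cQ(7^{20})$ & $90$
\end{tabular}
\vspace{1em}
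\caption{Orbit closures of generic polyhedra with Platonic cone angles. A quadratic stratum stands for the double covers of one of its components. The regular solids have orbit closures of dimension $2$.}
\label{table:platonic}
\end{table}

\section{Fractional parts on sieved sets}\label{sect:sieve}

In general $\Omega_{-1}$ or $\Omega_3$ may vanish, and then the induction of \S\ref{sect:convex} cannot start. We will instead apply (R1) and (R2) to randomly chosen units. This section shows that $S$ is rarely small on the sets of units that arise.

\begin{definition}
Let $\ell\in\{6,12,60\}$. A \emph{sieved set of level $\ell$} is a non-empty subset of $(\bZ/k)^\times$ defined by prescribing the class modulo $\gcd(k,\ell)$ and, for each prime $p$ dividing $k$ but not $\ell$, forbidding at most one non-zero class modulo $p$.
\end{definition}

We write $\bP$ and $\bE$ for probability and expectation with respect to a uniformly chosen element $a$ of a sieved set. The residues of $a$ modulo the maximal prime powers dividing $k$ are independent. A sieved set of level $6$ or $12$ is a disjoint union of sieved sets of level $60$. A sieved set of level $12$ makes up at least half of one of level $6$.

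\subsection{Many vertices}

\begin{lemma}\label{lem:tail}
Let $\theta_1,\dots,\theta_m\in\frac1k\bZ$ be non-integers, and let $0<s<m/30$. On any sieved set of level $6$,
$$\bP\Big(\sum_{i=1}^m\{a\theta_i\}\leq s\Big)\leq\frac{m}{9(m-30s)}.$$
On a sieved set of level $12$, the probability is at most twice this bound.
\end{lemma}

\begin{proof}
Let $f(x)=\max(0,1-30x)$. On the event in question we have $\sum f(\{a\theta_i\})\geq m-30s$. By Markov's inequality, it suffices to show that $\bE f(\{a\theta\})\leq1/9$ at level $6$, for each non-integer $\theta\in\frac1k\bZ$.

Let $q$ be the denominator of $\theta$. Then $\{a\theta\}=j/q$, where $j\in\{1,\dots,q-1\}$ is uniformly distributed on a sieved set of level $6$ modulo $q$. If $q\leq30$ then $f(j/q)=0$, so assume $q>30$. Since $f$ is non-increasing on $[0,\infty)$ with integral $1/60$,
\begin{equation}\label{eq:progression}
\sum_{r\geq0}f(x+r\delta)\leq f(x)+\frac1{60\delta}\qquad\text{for }x\geq0,\ \delta>0.
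\end{equation}

Suppose first that $q$ has a prime factor $p\geq17$. Conditioned on its class modulo $q/p$, the number $j$ is uniform on at least $p-2$ values, and the corresponding $j/q$ lie in a progression with difference $1/p$. By \eqref{eq:progression},
$$\bE f(j/q)\leq\frac{1+p/60}{p-2}\leq\frac{77}{900}<\frac19.$$

Otherwise, let $d=\gcd(q,6)$, and let $\kappa=\prod(1-2/p)$, where $p$ runs over those of $5,7,11,13$ that divide $q$. Then $j$ takes at least $\kappa q/d$ values, all in one class modulo $d$. By \eqref{eq:progression},
$$\bE f(j/q)\leq\frac1\kappa\left(\frac dq\Big(1-\frac{30}q\Big)+\frac1{60}\right).$$
If at most one of the four primes divides $q$, then $\kappa\geq3/5$. Since $(1-30/q)/q\leq1/120$, the right side is at most $\frac53(\frac1{20}+\frac1{60})=\frac19$. If exactly two of them divide $q$, then $\kappa\geq3/7$ and $d/q\leq1/35$, and it is at most $\frac73(\frac1{35}+\frac1{60})=\frac{19}{180}<\frac19$. If three or four do, then $\kappa>1/4$ and $d/q\leq1/385$, and it is at most $4(\frac1{385}+\frac1{60})<\frac19$.
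\end{proof}

In particular, if $n\geq100$, then on every sieved set of level $6$ we have
\begin{equation}\label{eq:B}
\bP\big(S(a)=1\big)\leq\frac{10}{63},\qquad \bP\big(S(a)\leq2\big)\leq\frac5{18}.
\end{equation}
At level $12$ the bounds become $20/63$ and $5/9$.

\subsection{Angles with no short relation}

\begin{lemma}\label{lem:equi}
For each $n\geq4$ there is a constant $C(n)\geq3$ such that, if (C) holds, then on every sieved set of level $60$,
$$\bP\big(S(a)=1\big)<\frac15,\qquad \bP\big(S(a)\geq3\big)>0,\qquad \bP\big(S(3a)\geq2\big)>0.$$
\end{lemma}

\begin{proof}
Take a sequence of angle vectors satisfying (C) with constants tending to infinity, and a sieved set of level $60$ for each of them. It suffices to show that the inequalities hold eventually. We claim that $a\mu$ equidistributes in the torus
$$\bT=\Big\{x\in(\bR/\bZ)^n:\ \sum x_i=0\Big\}.$$
The non-trivial characters of $\bT$ are given by the vectors $h\in\bZ^n$ whose entries are not all equal. For such an $h$, the denominator $q$ of $\theta=\sum h_i\mu_i$ tends to infinity, since otherwise $qh$ would violate (C). The expectation $\bE\,e^{2\pi ia\theta}$ is a product of factors of modulus at most one, indexed by the maximal prime powers $p^e$ dividing $q$. The factor vanishes if $p$ is odd and $e\geq2$, or if $p=2$ and $e\geq3$, because the distribution of $a$ modulo $p^e$ is then invariant under adding $p^{e-1}$. If $p\geq7$ and $e=1$, its modulus is at most $2/(p-2)$. So the product tends to zero as $q\to\infty$, and the claim follows from Weyl's criterion. It follows that $3a\mu$ equidistributes as well.

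The function $\sum\{x_i\}$ is locally constant off a closed null subset of $\bT$. It takes each of the values $1$ and $n-1$ on a set of measure $1/(n-1)!$. Since $1/(n-1)!\leq1/6$ and $n-1\geq3$, the inequalities follow.
\end{proof}

We fix these constants $C(n)$. Combining \eqref{eq:B} and Lemma \ref{lem:equi} gives:

\begin{corollary}\label{cor:three}
If (B) or (C) holds, every sieved set of level $6$ or $12$ contains an $a$ with $S(a)\geq3$.
\end{corollary}

\section{The field of definition}\label{sect:field}

Throughout this section we assume (B) or (C). We show that $\Gamma$ is the whole group of units, which by Lemma \ref{lem:Gamma} means that $T$ is defined over $\bQ$. A character sum leaves only one other possibility, the field $\bQ(\sqrt3)$ (\S\ref{sect:characters}), and we exclude it separately (\S\ref{sect:twelve}). The rule (R2) then finishes the proof (\S\ref{sect:finish}).

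\subsection{A character sum}\label{sect:characters}

\begin{lemma}\label{lem:twelve}
Either $\Gamma=(\bZ/k)^\times$, or $12$ divides $k$ and $\Gamma$ consists of the units congruent to $\pm1$ modulo $12$.
\end{lemma}

\begin{proof}
Let $\chi$ be a character of $(\bZ/k)^\times$ which is trivial on $\Gamma$. Since $-1\in\Gamma$, it suffices to show that the conductor of $\chi$ divides $12$.

Let $W$ be the set of $u$ such that $u$ and $2-u$ are both units. It is a sieved set of level $6$, and it is preserved by $u\mapsto2-u$. Let $E$ be the average of $\chi(2/u-1)$ over $W$. Writing $\chi=\prod\chi_p$ according to the maximal prime powers $p^e$ dividing $k$, we get a factorization $E=\prod E_p$ with $|E_p|\leq1$.

For odd $p$, the residue of $2/u-1$ modulo $p^e$ is uniformly distributed on the units not congruent to $-1$ modulo $p$. If $\chi_p$ is non-trivial, its sum over these units is the negative of its sum over the $p^{e-1}$ units congruent to $-1$. Hence $|E_p|=1/(p-2)$ if $\chi_p$ has conductor $p$, and $E_p=0$ if the conductor is larger. For $p=2$, the residue of $2/u-1$ is uniformly distributed on the classes of integers congruent to $1$ modulo $4$. So $E_2=0$ unless the conductor of $\chi_2$ divides $4$. Consequently, the conductor of $\chi$ divides $12$ if $|E|>1/3$, and it divides $60$ if $|E|>1/5$.

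Call $u\in W$ \emph{good} if $S(u)\geq2$ and $S(2-u)\geq2$. By (R1), we have $\chi(2/u-1)=1$ for good $u$. Therefore
$$|E|\geq 1-2\,\bP(u\text{ is not good})\geq1-4\,\bP\big(S(u)=1\big).$$
In case (B), this gives $|E|\geq23/63>1/3$ by \eqref{eq:B}, and we are done.

In case (C), Lemma \ref{lem:equi} gives $|E|>1/5$. So $\chi(2/u-1)$ depends only on the class of $u$ modulo $\gcd(k,60)$. The elements of $W$ in one such class form a sieved set of level $60$, and so does its image under $u\mapsto2-u$. By Lemma \ref{lem:equi}, each of these sets contains a good element. Hence $\chi(2/u-1)=1$ on all of $W$. Thus $E=1$, and the conductor divides $12$.
\end{proof}

\subsection{Excluding the modulus twelve}\label{sect:twelve}

\begin{proposition}\label{prop:rational}
We have $\Gamma=(\bZ/k)^\times$.
\end{proposition}

\begin{proof}
Suppose that the second alternative of Lemma \ref{lem:twelve} holds. We first observe that
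\begin{equation}\label{eq:three}
N^1_c=0\qquad\text{for all }c\equiv3\pmod{12}.
\end{equation}
Indeed, the units $a\equiv-1\pmod{12}$ for which $a+c-1$ is a unit form a sieved set of level $12$. For these, both $a$ and $a+c-1$ lie in $\Gamma$. One of them has $S(a)\geq3$ by Corollary \ref{cor:three}, and (R2) applies. We now distinguish two cases.

\smallskip
\emph{Case 1: some $\mu_i$ lies in $\{\frac13,-\frac13,-\frac23\}$.} Since $C(n)\geq3$, condition (C) fails, so $n\geq100$. The units $a\equiv-1\pmod{12}$ for which $c=4-a$ is a unit form a sieved set of level $12$, and so do the corresponding values of $c$. Since $\frac59+\frac{20}{63}<1$, we can choose such an $a$ with $S(a)\geq3$ and $S(c)\geq2$.

We have $\Omega_a\subset V$. Since $c\equiv5\pmod{12}$, we have $V_{-c}=0$, and so $\alpha_c\in\Omega\cap V^\perp$. By Proposition \ref{prop:product}, the classes of
$$\psi=\frac{\alpha_a\alpha_c}{\omega}\qquad\text{and}\qquad(z-z_i)\,\psi$$
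lie in $N_3$. By \eqref{eq:three} and Lemma \ref{lem:split}, $N_3$ is contained in $H^1(X)$, so both forms have zero residues. On the other hand, $a\equiv c\equiv-1\pmod3$, and therefore
$$\ord_i\psi=\mu_i-2\{-\mu_i\}\in\{-1,-2\}.$$
So one of the two forms has simple poles over $z_i$, a contradiction.

\smallskip
\emph{Case 2: no $\mu_i$ lies in $\{\frac13,-\frac13,-\frac23\}$.} We claim that every sieved set of level $12$ contains a $u$ with $S(3u)\geq2$. Under (C), this is part of Lemma \ref{lem:equi}. Under (B), let $m$ be the number of indices with $3\mu_i\notin\bZ$. The other $n-m$ indices have $\mu_i=2/3$, so
$$2=\sum\mu_i>\tfrac23(n-m)-m.$$
Thus $m>(2n-6)/5$, and $m\geq39$. Applying Lemma \ref{lem:tail} to these $m$ numbers $3\mu_i$ shows that $S(3u)\leq1$ has probability at most $78/81$, which proves the claim.

Choose units $u_1\equiv1$ and $u_5\equiv5\pmod{12}$ with $S(3u_1)\geq2$ and $S(3u_5)\geq2$. Let $c$ be either $3u_1$ or $3u_5$. Then $c\equiv3\pmod{12}$, so $\Omega_c\subset V$ by \eqref{eq:three} and \eqref{eq:conseq}. Now apply (R2) to the pair $(c,-c)$. This is allowed because $c+(-c)-1=-1\in\Gamma$, $S(c)\geq2$ and $-c\neq0$. We obtain $N^1_{-c}=0$, and so $\Omega_{-c}\subset V$. Hence $V$ contains the non-zero space
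$$H^1(X)_c=\Omega_c\oplus\overline{\Omega_{-c}}.$$
If $\sigma$ lies over $u_5/u_1$, it carries $H^1(X)_{3u_1}$ to $H^1(X)_{3u_5}$, so $\sigma V\cap V\neq0$. By Lemma \ref{lem:Gamma}, $u_5/u_1\in\Gamma$. This is a contradiction, since $u_5/u_1\equiv5\pmod{12}$.
\end{proof}

\subsection{The remaining characters}\label{sect:finish}

\begin{proposition}\label{prop:BC}
If (B) or (C) holds, then generic spheres have maximal orbit closure.
\end{proposition}

\begin{proof}
Let $c$ be odd, and consider the units $a$ for which $a+c-1$ is a unit. If $k$ is even then $c-1$ is even, so there is no further condition modulo $2$. If $3$ divides $k$, at least one non-zero class modulo $3$ is allowed. So these units contain a sieved set of level $6$, and by Corollary \ref{cor:three}, one of them has $S(a)\geq3$. By Proposition \ref{prop:rational}, both $a$ and $a+c-1$ lie in $\Gamma$. Rule (R2) gives $N^1_c=0$, and Lemma \ref{lem:goal} applies.
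\end{proof}

\section{Exceptional shapes, polygons and counting}\label{sect:conseq}

To describe the spheres that are not generic, we use a finiteness theorem of Eskin, Filip and Wright.

\begin{theorem}[{\cite[Theorem 1.5]{EFW}}]\label{thm:EFW}
In each genus, all but finitely many orbit closures have rank one and degree at most two. All but finitely many of those of rank one and degree two are contained in a fixed finite union of orbit closures of rank two.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Almost every sphere is generic, so the first statement follows from Propositions \ref{prop:A} and \ref{prop:BC}.

Now let $k\notin\{2,3,4,6\}$. The group of absolute periods of any unfolding is invariant under multiplication by $\zeta$, so it is not a lattice in $\bC$. Hence the orbit closure of an unfolding cannot have rank one and degree one. Moreover, there are at least four units modulo $k$, each contributing $n-2\geq2$ to $\dim V$. So $\cM_\mu$ has rank at least four, and it is not contained in any orbit closure of rank two.

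By Theorem \ref{thm:EFW}, there are finitely many orbit closures $\cM'$, none containing $\cM_\mu$, whose union contains every unfolding with orbit closure smaller than $\cM_\mu$. The set of spheres without maximal orbit closure is the union of the corresponding proper sets $Z(\cM')$, which has the stated form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:polygons}]
Fix the directions $v_1,\dots,v_n\in\bC$ of the sides, as unit vectors. The side lengths $(l_1,\dots,l_n)$ then range over an open subset of the real vector space $\{l\in\bR^n:\sum l_jv_j=0\}$, which has dimension $n-2$. The class $[\omega]\in H^1(X,\Sigma)_1$ depends real-linearly on $l$. Conversely, $l_j$ is a complex-linear function of this class: it is the period along a lift of the $j$th side, divided by $v_j$. (Marking all the points over the vertices does not change the eigenspace of character $1$, because no $\mu_i$ is an integer.) So vectors $l$ that are independent over $\bR$ give classes that are independent over $\bC$, and the classes of polygons span $H^1(X,\Sigma)_1$.

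It follows that a proper complex subspace meets the space of side lengths in a proper real subspace. Hence almost every polygon has a generic double. If $k\notin\{2,3,4,6\}$, the exceptional polygons form a closed nowhere dense set.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:count} and \ref{cor:dodec}]
By \cite[Theorem 2.12]{EMM}, the limit in Corollary \ref{cor:count} exists for every translation surface. For a surface of area one, it equals the Siegel--Veech constant of the natural measure on its orbit closure. By Theorem \ref{thm:main} and Corollary \ref{cor:polygons}, that orbit closure is $\cM$. Corollary \ref{cor:dodec} follows from Theorem \ref{thm:main} with $k=10$, together with Example \ref{ex:platonic}.
\end{proof}

\end{document}
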